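# The sharp threshold for the collapse of Gromov's random groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gromov proved that random groups pass from infinite hyperbolic to trivial at density 1/2. We locate this transition exactly. With $m$ generators and cyclically reduced relators of length $l$, the group collapses at $(c_*+o(1))(2m-1)^{l/2}l^{-3}$ relators, where $c_*$ is an explicit constant given by a Bessel function. For freely reduced relators the exponent is $4$. Hyperbolicity is lost at the same order of magnitude, but it already fails with positive probability at every constant fraction of the collapse threshold.

## 1. Introduction

Fix $m\ge2$ and put $q=2m-1$. Let $G=\langle x_1,\dots,x_m\mid r_1,\dots,r_N\rangle$. The $r_i$ are independent and uniform among the cyclically reduced words of length $l$ (the *cyclic model*) or the freely reduced words of length $l$ (the *reduced model*). "A.a.s." means with probability tending to $1$ as $l\to\infty$. Logarithms written $\log$ are to base $q$.

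For $N=q^{dl}$, the group is a.a.s. infinite hyperbolic if $d<1/2$ and of order at most $2$ if $d>1/2$ (Gromov [Gr], Ollivier [Ol]). Blachar, Greenfeld and Shideler [BGS] recently found the corresponding transition for random semigroups, with nondegenerate behaviour at density exactly $1/2$. Groups have already collapsed at that density. This leaves the question of where their transition occurs and what happens there.

The best previous bounds are due to Duchin, Jankiewicz, Kilmer, Lelièvre, Mackay and Sánchez [DJ], building on an argument of Kozma. In the reduced model, a.a.s.

- $G$ is infinite hyperbolic if $N\le q^{\,l/2-10^5l^{2/3}\log^{1/3}l}$;
- $|G|\le2$ if $N\ge q^{l/2}\,l^{-1/4}\log l$.

They asked for a function $g$ and constants $c_1<c_2$ such that $c_1q^{l/2}/g(l)$ relators give a hyperbolic group and $c_2q^{l/2}/g(l)$ relators give collapse. They also conjectured that the two thresholds agree.

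Let $I_0,I_1$ be the modified Bessel functions. With $\alpha$ and $\Phi$ as in the table, put
$$\omega=\frac{(q-1)^2}{q(q+1)},\qquad \rho=\min_{t>0}\frac{\Phi(t)}{t^2},\qquad c_*=\frac1{\omega\rho}.$$

| model | $\alpha$ | $\Phi(t)$ | $c_*$ |
|---|---|---|---|
| cyclic | $3$ | $2I_0(t)$ | $\approx0.951\,\frac{q(q+1)}{(q-1)^2}$ |
| reduced | $4$ | $\frac{q-1}{q+1}\,\frac{I_1(t)}t$ | $\approx6.94\,\frac{q(q+1)^2}{(q-1)^3}$ |

**Theorem.** In either model, let $N=c\,q^{l/2}l^{-\alpha}>m$, where $c=c(l)$.

**(a)** If $\liminf c>c_*$, then a.a.s. $|G|\le2$.

**(b)** If $\limsup c<c_*$, then a.a.s. $G$ maps onto a torsion-free non-elementary hyperbolic group. In particular, $G$ is infinite.

**(c)** If $c\to0$, then a.a.s. $G$ itself is torsion-free, non-elementary and hyperbolic. If $c$ tends to a limit in $(0,c_*)$, then $G$ contains $\mathbb Z^2$ with probability bounded away from $0$.

So the function sought in [DJ] is $g(l)=l^4$, and every $c_2>c_*$ works. The two thresholds agree in order of magnitude, but no constant $c_1>0$ gives hyperbolicity a.a.s. We make no claim at $c=c_*$.

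Part (a) is a second moment argument, in the spirit of [LP] for random 2-complexes. The main work is (b), where diagrams may repeat relators. Starting from Ollivier's device of ordering relators by multiplicity, we show that a diagram with small boundary is nearly a covering of a surface built from distinct relators. We then use this structure to describe its relators more briefly than random words allow.

## 2. Preliminaries

Put $L=\log l$. Powers of $L$ are rounded to integers where needed.

Let $R$ be the list of cyclic reductions of the $r_i$. The expected number of entries of $R$ equal to a given cyclically reduced word $w$ is
$$p(w)=c\,\pi_{|w|}\,l^{-3}q^{-|w|/2}.$$
In the cyclic model, $\pi_l=1+o(1)$. In the reduced model, $\pi_l=\frac q{(q+1)l}$, and $\pi_b=\frac{q-1}{(q+1)l}$ for $0<b<l$ with $b\equiv l \pmod 2$. All other $\pi_b$ vanish. In both models
$$\Phi_l(t):=\sum_b\pi_b\frac{2b}l\,I_0(tb/l)\longrightarrow\Phi(t),$$
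both pointwise and coefficientwise.

### Gluings

Consider a list of cyclically reduced words, called relators. A *position* is an occurrence of a letter in a relator. A *pair* consists of two distinct positions with equal or inverse letters.

Prolong a pair along both cyclic words, in the same direction if its letters are equal and in opposite directions otherwise. Continue as long as the letters remain equal, respectively inverse. The resulting sequence of pairs is a *match*. Each pair lies in exactly one match. All matches are finite if no relator is a proper power and no two relators are conjugate up to inversion.

A *gluing* is a finite set of polygons (*faces*) labelled by relators, with some sides glued in twos. Two glued sides form an *edge*, and every edge must lie over a pair. An *arc* is a maximal sequence of edges that are consecutive on both faces.

Regard faces as discs and arcs as ribbons, and cap the boundary circles. The caps are the *vertices*, and the degree of a vertex is its number of arc ends. The gluing is *planar* if the resulting surface is a union of spheres.

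A vertex without unglued sides has degree at least $3$. If its degree is $3$, then the three outgoing letters are distinct, so all three matches end there.

**Lemma 1.** Consider a planar gluing with $k$ faces and $u$ unglued sides.

(i) $\#\text{arcs}+\sum_v(\deg v-3)\le3k$.

(ii) Let $E$ be a set of arcs among a set $F$ of faces, and suppose the other faces form $s$ connected clusters. Then $|E|\le3|F|+2s+2u$.

*Proof.* Part (i) is Euler's formula. For (ii), Euler's formula in each sphere meeting $F$ gives $3|F|-|E|=6+\sum(d-3\chi)$. The sum is over the complementary regions, and $d$ counts the ribbon sides bordering a region.

Apart from the case of a single face with no arcs, a negative term comes from a disc with $d\in\{1,2\}$. Such a disc contains another face or an unglued side. Otherwise its vertices would form a tree with all degrees at least $3$ and at most two outgoing arcs. ∎

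### Cited facts

**(F1)** [LT] A planar graph on $n$ vertices has a set of $O(n/\sqrt s)$ vertices whose removal leaves components of size at most $s$.

**(F2)** [BC] A fixed closed surface carries at most $C^j$ trivalent maps with $j$ faces.

**(F3)** [Da] A convex subset of $[0,X]^d$ with volume $V$ contains at most $V+(X+1)^d-X^d$ lattice points.

**(F4)** Take a trivalent plane map with $n\ge4$ numbered faces and integer perimeters $b_1,\dots,b_n$ of even sum. In the dual graph, choose a connected spanning subgraph with a unique cycle, of odd length. Use the lengths of the other $2n-6$ edges as free coordinates. The remaining lengths are integer affine functions of these, with coefficients of absolute value at most $2$.

In these coordinates, the volumes of the sets of positive metrics, summed over all maps, total
$$V_n(b)=(n-3)!\,[x^{n-3}]\prod_{i=1}^nI_0(b_i\sqrt x).$$
This is Kontsevich's genus zero volume [Ko]. It is the leading term of Norbury's lattice count [No], for which an explicit formula is given in [BGM, §2.1].

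### Shapes

A *shape* is a trivalent map with numbered faces, positive integer edge lengths, and a starting point and direction on each face. Its *weight* is $\prod\pi_{b_i}$, where the $b_i$ are the perimeters.

There are $(q+1)q^{h-1}$ reduced words of length $h$. Their first and last letters are independent and uniform, up to an error exponentially small in $h$. Three uniform letters are distinct with probability $q(q-1)/(q+1)^2$. Hence a shape with $v\le L^{O(1)}$ vertices and all lengths at least $L^2$ has
$$(1+o(1))\,\omega^{v/2}q^{\sum b_i/2}\tag{1}$$
labellings by letters in which every face is cyclically reduced.

## 3. Collapse: proof of (a)

By monotonicity we may assume that $c$ tends to a limit greater than $c_*$. Put $n=2\lceil L^2\rceil$.

We claim that the spherical shapes with $n$ faces and all lengths at least $\sqrt l$ have total weight at least
$$(n-3)!\,l^{3n-6}(\rho-o(1))^n.\tag{2}$$
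By (F4),
$$\sum_bV_n(b)\prod_i2b_i\pi_{b_i}=(n-3)!\,l^{3n-6}\,[y^{n-3}]\Phi_l(\sqrt y)^n.$$
The last coefficient is $(\rho+o(1))^n$ by the local limit theorem. To pass from volumes to shapes, we first make all lengths at least $2\sqrt l$.

- In the reduced model, restrict to $b_i\le l-l^{2/3}$, which does not change the limit $\Phi$. Then add $2\lceil\sqrt l\rceil$ to every length. This preserves parities and does not decrease $2b_i\pi_{b_i}$.
- In the cyclic model, each polytope is $l$ times a fractional perfect matching polytope, so its vertices have coordinates in $\{0,l/2,l\}$. If it contains a positive metric, it therefore contains a point with all coordinates at least $l/(6n)$. Contract it towards that point by the factor $1-l^{-1/3}$. This loses a fraction $o(1)$ of the volume.

Now round the free coordinates down. Lengths change by $O(n)$, and each lattice point receives volume at most $1$. This proves (2).

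Fix distinct letters $x,y$. In one of these shapes, mark a unit edge in the middle of an arc, and let its two sides read $x$ and $y$. The number of labellings is still given by (1), up to a constant factor. If all face words belong to $R$, then $x=y$ in $G$ by van Kampen's lemma.

Call a labelling *rigid* if no two distinct directed paths of length $\lfloor\sqrt l/20\rfloor$, avoiding the vertices and the mark, carry the same word. All but a fraction $q^{-\Omega(\sqrt l)}$ of labellings are rigid.

In a rigid labelling, the matches of length at least $\sqrt l/3$ are exactly the arcs, with the marked arc split in two. Indeed, such a match contains a stretch of length $\lfloor\sqrt l/20\rfloor$ on which both sides avoid the vertices and the mark. So the tuple of face words determines the shape up to reflection.

Let $Z$ count the $n$-sets of entries of $R$ that are the faces of a rigid labelling. By (1) and (2),
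$$\mathbb EZ\ge l^{-6}(c\,\omega\rho-o(1))^n\to\infty.$$

Condition on the words of one such set, and consider the sets that overlap it properly. There are $l^{O(n)}$ choices of shape and overlap. Some arc separates a shared face from an unshared one. So if the unshared faces have total perimeter $S$, at most $(S-\sqrt l)/2$ letters remain free. The unshared faces contribute a factor $\prod p(w)\le q^{-S/2}$. Therefore
$$\mathbb EZ^2\le(\mathbb EZ)^2+\big(1+l^{O(n)}q^{-\sqrt l/2}\big)\mathbb EZ.\tag{3}$$
Thus $Z>0$ a.a.s. All generators and their inverses are then equal in $G$, so $|G|\le2$. ∎

## 4. Reduction of (b) and (c) to one proposition

For all upper bounds from now on, we replace $c$ by a constant upper bound that is less than $c_*$.

An *exceptional surface* is a labelled shape with the following properties:

- it is connected, possibly non-orientable, and has $\chi\ge0$;
- its faces are at most $L^2$ distinct entries of $R$;
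- all its arcs have length at least $L^{20}$.

Choose a maximal family of exceptional surfaces that use disjoint sets of entries, and include a torus if one exists. Form a list $R'$ by replacing the faces of these surfaces with the cyclic reductions of their arc labels. Call the added relators *new* and the retained ones *old*.

Then $G$ maps onto $G'=\langle x_1,\dots,x_m\mid R'\rangle$. Each of these surfaces has at least as many arcs as faces, so $|R'|\ge N$. Put
$$p'(w)=p(w)\ \text{ for old words},\qquad p'(w)=q^{-3|w|/4-L^{20}/5}\ \text{ for new words}.$$

**Lemma 2.** Let $w_1,\dots,w_j$ be words, each declared old or new, with $j\le l^{10}$. The expected number of tuples of distinct entries of $R'$ with these words and types is at most $\prod p'(w_i)$.

*Proof.* Specify which new words come from the same surface, the shapes of these surfaces, and the arcs concerned. There are $q^{O(L^3)}$ choices per new word. For each shape, $\prod p$ summed over all labellings of the arcs by reduced words is at most $q^{O(L^2)}$.

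Prescribing the cyclic reduction $w$ of an arc of length $h$ replaces a factor $q^h$ in this bound by $q^{(h-|w|)/2}$. The exponent saved is $(h+|w|)/2\ge3|w|/4+L^{20}/4$. The surfaces and the old words use distinct entries of $R$, so the bounds multiply. ∎

Summing this bound over proper powers and over conjugate pairs shows that a.a.s. all matches of $R'$ are finite. We assume this from now on.

Consider the following condition on a gluing.

> **(M)** If the match of an arc $e$ goes on beyond an end of $e$, then one of the two sides following that end is unglued, lies on $e$, or lies on a longer arc.

**Proposition 3.** A.a.s. there is no planar gluing over $R'$ that satisfies (M), has $1\le k\le l^{10}$ faces, and has $u\le k/l$ unglued sides.

*Proof of (b) from Proposition 3.* Condition (M) survives the deletion of faces. Suppose a planar gluing of any size satisfies (M) and has $u\le k/(2l)$. By (F1), deleting $O(k/l^5)$ faces leaves components with at most $l^{10}$ faces. This creates $O(k/l^4)$ unglued sides, so some component contradicts Proposition 3. Hence every nonempty planar gluing satisfying (M) has $k<2lu$.

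We use pictures, the duals of van Kampen diagrams [BP]. Fix either a boundary word or a nonzero class in $\pi_2$ of the presentation complex of $G'$. Among the pictures representing it with the fewest discs, choose one whose decreasing list of arc lengths is lexicographically largest.

No position is glued to itself, since that would give a cancelling pair of discs. So the picture defines a planar gluing. If (M) failed at $e$, a bridge move would lengthen $e$ and shorten only other arcs that are no longer than $e$. Hence (M) holds.

It follows that every word $w$ trivial in $G'$ has area at most $2l|w|$, and that $\pi_2=0$. So $G'$ is hyperbolic and has an aspherical presentation. It is therefore torsion-free. It is non-elementary because $\chi(G')=1-m+|R'|\ge2$. ∎

*Proof of (c).* An exceptional surface with $j$ faces has $e\le3j$ arcs. The shapes on a given map have total weight at most $C^jl^e$. In the cyclic model this uses the independence of the $j$ perimeter equations, which holds because the dual graph is not bipartite. By (1) and (F2), the expected number of exceptional surfaces is at most $\sum_{j\ge1}(Cc)^j$. So if $c\to0$, then a.a.s. $G=G'$.

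Now let $c$ have a limit in $(0,c_*)$. On a torus tiled by two hexagons, the shapes with all lengths at least $l/10$ have total weight of order $l^6$. The number $Z$ of two-element sets of entries that form a rigid labelling therefore has mean of order $c^2$. It satisfies (3), by the same proof. So an exceptional torus $T$ exists with probability bounded away from $0$.

Let $\mathcal N$ be the normal closure of $R'$ in the free group $F$. By asphericity, $\mathcal N/[F,\mathcal N]$ is free abelian on $R'$. Project it onto the coordinates given by the arcs of $T$. This defines a conjugation-invariant homomorphism $\mathcal N\to C_1(T)$. It sends the face words of $T$ to boundaries and all other entries of $R$ to $0$. The composition
$$\pi_1(T)\to\mathcal N/\langle\!\langle R\rangle\!\rangle\to C_1(T)/B_1(T)$$
is the inclusion of $H_1(T)=\mathbb Z^2$. Hence $\mathbb Z^2\le G$. ∎

## 5. Proof of Proposition 3

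### Codes

A *code* is a set of descriptions, fixed in advance, whose costs satisfy $\sum q^{-\text{cost}}\le1$. Each description determines a tuple of at most $l^{10}$ words, each declared old or new. An integer $n$ can be specified at cost $O(\log(n+2))$, and an outcome of probability $P$ at cost $-\log P$.

An *occurrence* is a description together with a tuple of distinct entries of $R'$ that spell its words. By Lemma 2 and Markov's inequality, a.a.s. the sum of $q^{-\text{cost}}/\prod p'(w_i)$ over all occurrences is at most $L$. By Jensen's inequality, any $J$ occurrences that use the same set $S$ of entries then satisfy
$$\text{average cost}\ \ge\ \sum_{r\in S}\log\frac1{p'(r)}+\log J-\log L.\tag{4}$$
We assume (4) for the two codes defined in Steps 1 and 6. The rest of the proof holds for every $R'$ with this property.

Suppose that a gluing $D$ as in Proposition 3 exists. By Lemma 1 it has $O(k)$ arcs. Let $M_r$ be the number of faces labelled $r$, and discard the relators with $M_r=0$. For a position $x$ of $r$, put $M_x=M_r$. Call a quantity *negligible* if it is $O(kL^{-5})$. Put $\mu=L^{10}$.

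### Step 1. Most positions have a fixed partner

An arc is *big* if its length is at least $2\mu$ and both its faces are old. An end of a big arc is *deep* if its match goes on for at least $\mu$ more pairs.

Each end of an arc $e$ has two corners, one on each face. A big arc *continues* $e$ at such a corner if it begins there with the next pair of the match of $e$. A corner at a deep end of $e$ is a *conflict* if a big arc begins there without continuing $e$.

Let $\nu_0(x,y)$ be the number of edges over the pair $\{x,y\}$.

**Lemma 4.**

(i) The sum $\sum_{\text{edges}}|\ln(M_x/M_y)|$ and the total perimeter of the new faces are $O(kL^2)$.

(ii) $\sum_x\big(M_x-\max_y\nu_0(x,y)\big)=O(kL^2)$.

(iii) The number of conflicts is negligible.

*Proof.* A family $\mathcal F$ of matches within a set $S$ of relators generates an equivalence relation on the positions of $S$. Its *rank* is the number of positions minus the number of classes. Our first code lists the lengths and types of the relators, then the matches, and then one letter for each class. By (4),
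$$\operatorname{rank}\mathcal F\le\sum_{r\in S}\frac{|r|}2-\sum_{r\in S\text{ new}}\frac{|r|}4+O(L)\,(|S|+|\mathcal F|).\tag{5}$$

(i) Put $\psi_r=1+\ln(k/M_r)$, so that $M_r\psi_r$ increases with $M_r$. For each relator, choose one of its faces uniformly at random. Apply (5) to $S_t=\{r:M_r\psi_r\ge t\}$, using the matches within $S_t$ of the arcs of the chosen faces.

Order the positions by decreasing multiplicity. The rank is at least the number of positions of $S_t$ that their chosen face glues to an earlier position. Take expectations and integrate over $t>0$. This gives
$$\sum_{\text{edges}}\max(\psi_x,\psi_y)\le\sum_{\text{faces }f}\psi_f\frac{|f|}2-\sum_{f\text{ new}}\frac{|f|}4+O(kL^2).$$
The left side equals $\sum_f\psi_f|f|/2+\frac12\sum_{\text{edges}}|\psi_x-\psi_y|-O(uL)$. This proves (i).

(ii), (iii) Now choose two independent faces for each relator, and take $S_t=\{r:M_r\ge t\}$. Let $\gamma_x$ be the probability that the matches of the arcs of these two faces pair $x$ with two different positions of multiplicity at least $M_x/2$.

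A position with $d$ partners contributes at least $d/(d+1)$ to the rank. Integrating (5) therefore gives
$$\frac12\sum_{\text{glued sides}}\min\Big(1,\frac{M_y}{M_x}\Big)+\frac1{12}\sum_xM_x\gamma_x\le\sum_f\frac{|f|}2+O(kL).$$
Here the side lies over $x$ and is glued to a side over $y$. By (i), $\sum M_x\gamma_x=O(kL^2)$.

Also by (i), only $O(kL^2)$ edges join multiplicities that differ by a factor greater than $2$. The two chosen faces glue $x$ to the same position with probability at most $\max_y\nu_0(x,y)/M_x$, so (ii) follows. At a conflict, the next $\mu$ positions receive two different partners from a single face. So there are $O(kL^2/\mu)$ conflicts. ∎

### Step 2. Bands

Let $\nu(x,y)$ count the edges of big arcs over $\{x,y\}$. Call the pair *canonical* if $\nu(x,y)>\frac23\max(M_x,M_y)$. Distinct canonical pairs are disjoint.

By Lemma 4, $\sum_x(M_x-\max_y\nu(x,y))=O(k\mu)$. Suppose $x$ lies in no canonical pair, and let $y$ maximize $\nu(x,y)$. Then either $\nu(x,y)\le0.9M_x$ or $M_y\ge1.35M_x$. Using Lemma 4(i) in the second case, we obtain:
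$$\text{all but }O(k\mu)\text{ sides of }D\text{ lie on big arcs over canonical pairs.}\tag{6}$$

A *run* is a maximal sequence of consecutive canonical pairs in a match. Its *weight* $M$ is the larger of the multiplicities of its two sides. Fix $\lambda\ge L^{20}$, to be chosen in Step 3. A run is *long* if its length is at least $\lambda$.

Three ends of long runs form a *tripod* if their six sides abut on the relators as they would at a trivalent vertex. The three matches then end there. A *band* is a long run, shortened by $\mu$ at each end that is not in a tripod.

An edge and its two sides are *settled* if the edge lies on a big arc and over a pair of a band. Cut the big arcs at their non-canonical edges. By (6) this gives $O(k\mu)$ portions, each with at most $\lambda$ unsettled edges. Hence
$$D\text{ has }O(k\mu\lambda)\text{ unsettled sides.}\tag{7}$$

A *flaw* is a maximal interval of unsettled sides within a lift to $D$ of one side of a band.

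**Lemma 5.** The number of flaws is negligible. So is the total weight of the long runs that share their match with another long run.

*Proof.* Join two deep ends if one continues the other. The components of this graph are paths and cycles. The ends in one component lie at the same point of the same match, and approach it alternately from the two directions.

Apply (M) to a longest arc $e$ with an end in a given component. One of the following sides is unglued, or lies on an arc $e'$ that is either $e$ or longer than $e$. The arc $e'$ cannot continue $e$, by the choice of $e$ and the finiteness of matches. So $e'$ borders a new face or there is a conflict. By Lemma 4, the number of components is negligible. In particular, the total variation of $\nu$ along matches, at distance at least $\mu$ from their ends, is negligible.

By (6), $O(k\mu/\lambda)$ flaws fill a whole lift. Every other flaw is adjacent to a big arc $e$ that follows the band, stops inside it, and is not continued at that corner. If this end of $e$ is deep, the corner is one of the two extremities of a path component.

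If it is not deep, then $e$ stops less than $\mu$ before a tripod. By (M), a following side is unglued or lies on an arc of length at least $2\mu$. That arc covers $\mu$ positions of the neighbouring band. It glues none of them to its partner in that band, because that band's match ends at the tripod. By Lemma 4(ii), this happens $O(kL^2/\mu)$ times.

For the second claim, (6) shows that the long runs with $\nu<0.9M$ throughout their middle half have total weight $O(k\mu/\lambda)$. Take any other long run that shares its match with a second one. Between its middle half and the first pair beyond its end facing the second run, $\nu$ drops by at least $0.2M$. These drops are counted by the total variation above. ∎

### Step 3. The deficit $a$

Let $b(\lambda)$ be the total weight of the long runs, and put
$$a=a(\lambda)=3k-b(\lambda)+k/L^2.$$
The number $a$ measures how far $D$ is from being trivalent with long arcs. We will gain $aL/4$ in description length and lose only $o(aL)$.

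Mark a middle pair of each band. A *band arc* is a big arc with an edge over a marked pair. By Lemma 5, the number of band arcs is $b(\lambda)$ up to a negligible error, and all but negligibly many of them have just one marked edge. Lemma 1(i) now gives $a\ge k/(2L^2)$ and
$$\#\{\text{other arcs}\}+\sum_v(\deg v-3)_+\le a.\tag{8}$$

The function $a(\lambda)$ is nondecreasing and at most $4k$. So we can choose $\lambda=L^{20i}$, with $1\le i\le(\log L)^2$, such that
$$b(\lambda)-b(\lambda L^{20})=O(a/\log L).\tag{9}$$
Write $\tilde O(\cdot)$ for bounds that hold up to a fixed power of $\log L$. Thus $\log\lambda=\tilde O(1)$.

The *band graph* has the relators as vertices and the bands as edges.

**Lemma 6.**

(i) The band ends that are not in tripods have total weight $O(a)$.

(ii) Let $n_0$ be the sum of $\min_rM_r$ over the bipartite components of the band graph that have an edge. Then $n_0\le\frac34a$, up to a negligible error.

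*Proof.* (i) Call a vertex *perfect* if it has degree $3$, has no unglued side, and its arcs are band arcs with one marked edge each. By (8), only $O(a)$ arc ends lie at other vertices.

Each end of a band arc with one marked edge represents an end of its band. Call a band end of weight $M$ *good* if more than $2M/3$ of its representatives lie at perfect vertices. The ends that are not good have total weight $O(a)$.

Matches end at perfect vertices. So at a good end, the run reaches the end of its match. A perfect vertex that represents three good ends therefore exhibits a tripod. Thus if a good end is in no tripod, each of its perfect representatives shares its vertex with a representative of an end that is not good. This proves (i).

(ii) We omit negligible errors. Let $e_0$ be the number of band arcs over the components in question, and let $b_v$ be the number of ends of band arcs at $v$. By Lemma 1(i),
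$$a\ge\sum_v\Big[(\deg v-3)+\tfrac12(\deg v-b_v)\Big].$$
At a vertex without unglued sides, the bracket is nonnegative. It is at least $b_v/4$ unless $\deg v=b_v=3$. In that case the vertex gives an odd closed walk in the band graph. Hence $a\ge e_0/2$.

At least $2n_0$ faces lie over these components. They form at most $n_0$ clusters, because a cluster without flaws contains every label of its component. Apply Lemma 1(ii) to the remaining faces and band arcs:
$$3k-a-e_0\le3(k-2n_0)+2n_0.$$
So $4n_0\le a+e_0\le3a$. ∎

### Step 4. Pieces, levels and blocks

A *gap* is a maximal interval of positions that lie in no band. A relator without bands is a single gap, beginning at its starting point. Bands and gaps are called *segments*. A *junction* is a point of a relator where two segment sides meet. Gaps and junctions are weighted by the multiplicity of their relator.

Two bands can meet only at a tripod. By Lemma 6 and (8), the gaps have total weight $O(a)$. By (7), their weighted total length is $O(k\mu\lambda)$.

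**Pieces.** Subdivide the arcs of $D$ at all lifts of junctions, on either side. Call the resulting parts *links*, and count each unglued side as a one-sided link. There are $O(k)$ links, and each is wholly settled or wholly unsettled.

By the proof of Lemma 6, all but $O(a)$ arcs are complete settled lifts of bands with tripods at both ends. These account for all but $O(a)$ lifts of band sides. So there are $O(a)$ unsettled links.

Join two links if they are consecutive on a face. This gives a planar graph of degree at most $4$. By (F1), breaking $O(k/\sqrt s)$ adjacencies divides the links into *pieces* of at most $s$ links. We use only $s\le L^{10}$.

For a piece $P$, let $h_P(x)$ be its number of sides over the position $x$. Let $\Delta_P$ be the total variation of $h_P$ around the relators, plus the number of maximal intervals in which $P$ meets flaws. Then
$$\sum_P\Delta_P=O(k/\sqrt s).\tag{10}$$
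Evaluate $h_P$ on each segment $\sigma$ at one fixed position. The values of $h_P$ on the two sides of a band differ only because of flaws. Hence
$$\sum_{\text{junctions }\sigma\sigma'}|h_P(\sigma)-h_P(\sigma')|=O(\Delta_P).\tag{11}$$

We transfer this partition to the segments by a standard rounding (compare [KT]). List the sets $\{\sigma:h_P(\sigma)\ge t\}$, for all $P$ and all integers $t\ge1$, in random order. *Cut* a junction if the first set containing one of its two segments does not contain the other. This has probability
$$\frac{\sum_P|h_P(\sigma)-h_P(\sigma')|}{\sum_P\max(h_P(\sigma),h_P(\sigma'))}.$$
The denominator is at least $2/3$ of the junction's weight. So the expected weight of the cut junctions is $O(k/\sqrt s)$. The uncut junctions connect the segments into components of size at most $2s$.

Unless stated otherwise, pieces and cuts refer to $s=L^{10}$.

**Levels.** Put $\theta=1/(\lambda\mu L)$. Choose $\zeta$ uniformly in $[0,1]$, and define the *level* of $r$ by
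$$W_r=\frac{\theta}{1-e^{-\theta}}\exp\Big(\theta\big(\lfloor\theta^{-1}\ln M_r-\zeta\rfloor+\zeta\big)\Big).$$
This is nondecreasing in $M_r$. It satisfies $\mathbb EW_r=M_r$ and $|W_r/M_r-1|\le\theta$. There are $O(L/\theta)$ levels.

Also cut all junctions of every band whose two sides have different levels. For a given band this has probability at most $|\ln(M_x/M_y)|/\theta$. By Lemma 4(i), the runs of length at least $\lambda L^{20}$ contribute expected weight $O(kL^2/(\theta\lambda L^{20}))$, which is negligible. The shorter runs are covered by (9).

**Blocks.** A *block* is a component of segments after all these cuts. Its level $W_B$ is the largest level of the relators it meets. These relators all have the same level, unless the block is a single band joining two levels. The cuts divide the relators into *strands*, and an uncut relator counts as one strand.

A block $B$ has $j_B$ strands, $e_B$ bands, $\mathrm{gap}_B$ gaps, $\mathrm{cut}_B$ incident cuts, and $v_B$ tripods with no junction cut. Put $\mathrm{bip}_B=1$ if $B$ is uncut, has a band and has bipartite band graph. Otherwise put $\mathrm{bip}_B=0$.

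For a quantity $X$ attached to blocks, write $\langle X\rangle=\mathbb E\sum_BW_BX_B$. We have $2e_B-3v_B=O(\mathrm{gap}_B+\mathrm{cut}_B)$. The estimates above give
$$\begin{gathered}\langle e\rangle=3k-a+k/L^2,\qquad\langle j\rangle=k+O(a),\qquad\langle v\rangle=2k+O(a),\\ \langle\mathrm{gap}\rangle=O(a),\qquad\langle\mathrm{cut}\rangle=o(a),\qquad\langle\mathrm{bip}\rangle\le(\tfrac34+o(1))a.\end{gathered}\tag{12}$$

Close each strand of $B$ into a disc, attach the bands as ribbons, and cap the boundary. The resulting surface has $\chi_B\ge j_B-e_B+v_B$, so $\langle\chi\rangle\ge-O(a)$.

The old relators contain no exceptional surface. So a block with $\chi_B\ge0$ has a gap, a cut, or more than $L^2$ strands. These blocks have expected total weight $O(a)$. Since $\chi_B\le2$ always, it follows that
$$\langle d\rangle=O(a),\qquad\text{where }d_B=1+\mathrm{gap}_B+\mathrm{cut}_B+|\chi_B|.\tag{13}$$

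### Step 5. Describing the pattern of a block

The *pattern* of a block is its isomorphism type without letters. It records the segments, their lengths and their junctions. It also records the type, starting point and direction of each uncut relator.

To count patterns, make a second set of cuts with $s=\sqrt L$. Delete a tripod of $B$ if it has a junction in this second set, or if one of its bands has an end outside the tripods of $B$. If $B$ has tripods and none has been deleted, delete one.

The remaining tripods and the bands joining them form disjoint ribbon graphs in the surface of $B$, each of size $O(\sqrt L)$. At most $2-\chi_B$ of them are non-planar. Delete the tripods of those as well, and call the remaining ribbon graphs *chunks*. The number $y_B$ of deleted tripods satisfies
$$\langle y\rangle=O(kL^{-1/4}+a\sqrt L).\tag{14}$$

**Lemma 7.** Patterns can be described at costs $\mathrm{pat}_B$ that satisfy
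$$\begin{aligned}\mathrm{pat}_B+\sum_{r\text{ old, uncut}}\log\pi_{|r|}\le{}&(e_B+\mathrm{bip}_B)L+j_B(\log\rho+o(1))\\&+O\Big((y_B+d_B)\log L+\mathrm{cut}_B\,L+\sum_{\text{gaps }\sigma}\log|\sigma|\Big).\end{aligned}$$

*Proof.* Give a pattern the weight $\prod\pi_{|r|}$, taken over its old uncut relators. We first record some parameters. We then choose among the patterns with those parameters, with probability proportional to weight. So it suffices to bound their total weight.

Record the lengths of the gaps and of the cut strands. A face of a chunk is *full* if no missing band points into it. A full face is an entire uncut relator. For each chunk, record:

- its number $e$ of edges;
- its number $f$ of full faces;
- its number $z=\sum(3-\deg)\ge1$ of missing band ends;
- the least integer $\beta\ge1$ such that its other faces have total perimeter at most $\beta l$.

A chunk has $h$ other faces, where $1\le h\le z$.

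Let $j'$ be the number of strands that are not full faces, and let $e'$ be the number of bands outside the chunks. Then $j'$, $e'$, $\sum z$ and $\sum\beta$ are all $O(y_B+d_B)$. Given the chunks, the remaining junctions can be specified in $L^{O(y_B+d_B)}$ ways.

*Counting one chunk.* We claim that the total weight of the possibilities, including starting points and directions on the full faces, is at most
$$l^{e}(\rho+o(1))^fL^{O(z)}C^{\beta}.\tag{15}$$
Put $n=f+h$. If $n\le3$, then $e=O(z)$ and the perimeter equations of the full faces are independent, so (15) is immediate.

Otherwise, prune the trees and suppress the vertices of degree $2$. This leaves a trivalent plane map with $3n-6$ edges. The chunk can be recovered from it in $L^{O(z)}l^{e-(3n-6)}$ ways. Since $n=O(\sqrt L)$, (F3) and (F4) bound the number of such metric maps, with numbered faces and perimeters $b$, by $V_n(b)+l^{2n-7+o(1)}$.

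Let $\tau$ minimize $\Phi(t)/t^2$. Then
$$V_n(b)\le(n-3)!\,(l/\tau)^{2n-6}\prod_i I_0(\tau b_i/l).$$
Sum over $b$, with weight $2b_i\pi_{b_i}$ on each full face, and forget the numbering of the faces. Using $I_0(x)\le \exp x$, we get at most
$$L^{O(z)}\,(l/\tau)^{2n-6}\,(l\,\Phi_l(\tau))^f\,(\beta l)^h\exp(\tau\beta).$$
This proves (15).

*Counting the rest.* It remains to show that the other band lengths and starting points have total weight at most
$$C^{j'}\,l^{\,e'+\mathrm{bip}_B+O(\mathrm{cut}_B)}.$$
This is trivial if $B$ has no band. In the reduced model it follows from $2b\pi_b\le2$.

In the cyclic model, the starting points and directions contribute at most $(2l)^{j'}$. The $e'$ lengths satisfy $j'$ perimeter equations. The rank of this system is $j'$ minus the number of bipartite components of the graph formed by these strands and bands.

Suppose a component has a band ending at a tripod of $B$. Then that band ends at a deleted tripod, whose three bands give an odd closed walk in the component.

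Suppose instead that no band of the component ends at a tripod of $B$. Then the neighbouring bands along its strands also have an end outside the tripods, so they belong to the component. By connectedness, the component is all of $B$.

So the rank is $j'$, unless $B$ itself is bipartite, in which case it is $j'-1$. In that case $\mathrm{bip}_B=1$ or $\mathrm{cut}_B\ge1$. ∎

By concavity, the gap lengths contribute $\tilde O(a)$ to $\langle\mathrm{pat}\rangle$. Cut relators can be added to the sum in Lemma 7, since $\pi_b\le1+o(1)$. Combining Lemma 7 with (12)–(14) gives
$$\langle\mathrm{pat}\rangle+\sum_{r\text{ old}}M_r\log\pi_{|r|}\le(3k-a/4)L+k\log\rho+o(k)+o(aL).\tag{16}$$

### Step 6. Describing the letters

There is one *variable* for each position in a gap and one for each pair in a band.

Let the levels be $W_1>W_2>\cdots$, and let level $i$ have $K_i$ blocks. List the blocks by decreasing level, in uniformly random order within each level. Within a block, first list the gaps, in the order of first visit by a walk around a spanning tree of its segments. These form the *gap part*. Then list the bands, which form the *band part*. The order within a block is a fixed function of its pattern, and each segment is read from one end to the other. Let $\xi_z$ be the letter of the variable $z$.

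Our second code describes the levels one after another, and may stop after any level. For level $i$ it gives:

1. the number $K_i$ and the patterns of the blocks;
2. the way strands assemble into the cut relators of this level, at cost $O(L)$ per cut;
3. the letters, using the predictor defined below.

The first $i$ levels determine all relators with $W_r\ge W_i$. The predictor combines two laws on sequences of letters. Each law is continued arbitrarily beyond the letters that it specifies.

**The base law.** On a block, this law is uniform on the assignments in which every segment is reduced and the three letters leaving each tripod are distinct. Let $U_z$ be its conditional law from $z$ onwards, given the earlier letters. Put $\kappa_0(z)=-\log U_z(\xi_z)$. As in (1),
$$\kappa_0(B)=\#\{\text{variables of }B\}+\tfrac12v_B\log\omega+O(d_B).\tag{17}$$
Every interval $I$ within a segment has $\kappa_0(I)\ge|I|-O(1)$.

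**The law $Q$.** Choose an integer $T\ge2$ and a subset $X\subseteq\{1,\dots,T\}$, given as a list of intervals. Choose also a list of identifications between intervals of $\{1,\dots,T\}$, each either direct or inverse. Every item costs $O(\log T)$.

Then generate the letters of $X$ in order. A letter that is identified with an earlier one, through a chain inside $X$, is determined by it. Any other letter is uniform, subject to not cancelling its predecessor in the same interval.

**The predictor.** We use the method of mixing past posteriors, due to Bousquet and Warmuth [BW]. After reading the variable $z$, the predictor holds a law $P_z$ for the future letters. Before reading $z$, it forms
$$\tilde P_z=(1-\eta_z)P_{z-1}+\frac{\eta_z}3\big(U_z+Q+\mathbb E_{z'}P_{z'}\big).$$
Here $\eta_z=1$ at the start of a part, and $\eta_z=l^{-2}$ elsewhere.

With probability $1/2$, the variable $z'$ is a uniform earlier variable. Otherwise, choose uniformly a level described so far and a block in it, and let $z'$ be the last variable of that block's gap part. If this variable is unavailable, use an arbitrary fixed law in place of $P_{z'}$.

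The letter $\xi_z$ costs $\kappa(z)=-\log\tilde P_z(\xi_z)$. The law $P_z$ is $\tilde P_z$ conditioned on this letter, with that letter removed.

**Lemma 8.** All intervals below lie within single parts.

(i) We have $\kappa(I)\le\kappa_0(I)+O(1)$ if $I$ starts a part, and $\kappa(I)\le\kappa_0(I)+O(L)$ otherwise.

(ii) For $I_1<\dots<I_n$,
$$\sum_j\kappa(I_j)\le-\log Q(\xi_{I_1}\cdots\xi_{I_n})+\sum_j\mathrm{toll}(I_j).$$
The toll is $\log K_i+\tilde O(1)$ for an entire gap part in level $i$, and $O(L)$ for any other interval.

*Proof.* For every word $w$ we have $q^{-\kappa(z)}P_z(w)=\tilde P_z(\xi_zw)$. Parts have length $o(l^2)$. So if $\tilde P_z\ge\varepsilon P$ at the start of $I$, and $I$ ends at $z'$, then
$$q^{-\kappa(I)}P_{z'}(w)\ge\tfrac\varepsilon2P(\xi_Iw).$$
For (i), take $P=U_z$. For (ii), take $P=Q$ for $I_1$, and for each later $I_j$ take the law held at the end of $I_{j-1}$. Multiply the resulting inequalities. Charge each interval for the factor $\eta$ at its start and for the probability of selecting its last variable. ∎

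**Lemma 9.**
$$\langle\kappa\rangle\le\sum_f\frac{|f|}2+k\log\omega+\mathbb E\sum_iW_iK_i\log K_i+o(k)+\tilde O(a).$$

*Proof.* Let $n_P(z)$ count the unsettled sides of the piece $P$ over the variable $z$, and put $n=\sum_Pn_P$. Call an edge *extra* if it does not lie over a pair of a band. An extra edge relates two distinct variables. Let $P$ have $A_P$ unsettled links and $g_P$ extra edges, and put $g=\sum_P g_P$.

*One piece.* Put $X_t=\{z:n_P(z)\ge t\}$ for $t=1,2,\dots$, and put $T_P=2+|X_1|$. Rank the variables by decreasing $n_P$. Assign each extra edge of $P$ to its later variable in this ranking, and let $\mathrm{own}(z)$ count the edges assigned to $z$.

A variable with $\mathrm{own}(z)\ge t$ owns edges in at least $t/2$ links. By greedy covering, there are $O(1+(A_P/t)\log T_P)$ links that contain an owned edge of every such variable. Choose one of these edges for each such variable. The chosen edges form a forest inside $X_t$.

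Use these links as the identifications in $Q$, with coordinates given by $X_1$. Over all $t$, the sets $X_t$ consist of at most $2A_P$ intervals within segments. Since $\sum_t\#\{z:\mathrm{own}(z)\ge t\}=g_P$, we obtain
$$\sum_t-\log Q(\xi_{X_t})\le\sum_zn_P(z)-g_P+O(A_P\log L\,\log^2T_P).$$
We have $\sum A_P=O(a)$, and $\sum A_PT_P=O(L^{10}k\mu\lambda)$ by (7). By concavity, the error terms total $\tilde O(a)$.

*Tolls.* Split each $X_t$ into maximal intervals within parts. By (11) and the spanning tree order, the total variation of $n_P$ within parts is $O(\Delta_P)$. On band parts, $n_P$ comes only from flaws. So by (10), over all $P$ and $t$, only negligibly many intervals fail to be entire gap parts.

The gap part of $B$ occurs at most $M_x\le W_B/(1-\theta)$ times, where $x$ is any of its positions. Lemma 8(ii) therefore gives
$$\sum_zn(z)\kappa(z)\le\sum_zn(z)-g+\frac1{1-\theta}\sum_iW_iK_i\log K_i+\tilde O(a)+o(k).\tag{18}$$

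*The remaining weight.* Let $W(z)$ be the level of the block of $z$, and put $w(z)=W(z)-(1-\theta)n(z)$. This is nonnegative, because $n=M_x$ on gaps and $n\le\frac23M$ on a band of weight $M$. The variation of $w$ within parts is negligible. Apply Lemma 8(i) to the superlevel sets of $w$ and integrate:
$$\sum_zw(z)\kappa(z)\le\sum_zw(z)\kappa_0(z)+O\Big(\sum_BW_B\Big)+o(k).$$
Add $1-\theta$ times (18). We have $\sum n\kappa_0\ge\sum n-O(a)$, since there are $O(a)$ unsettled links. We also have $\theta g=o(k)$, by (7). Using (12), (13) and (17), we get
$$\langle\kappa\rangle\le\mathbb E\sum_zW(z)-g+k\log\omega+\mathbb E\sum_iW_iK_i\log K_i+o(k)+\tilde O(a).$$

Finally, let $\Sigma$ be the sum of $\min(M_x,M_y)$ over all pairs of bands. The rounding to levels is monotone and unbiased, so
$$\mathbb E\sum_zW(z)=\sum_f|f|-\Sigma.$$
At most $\Sigma$ edges lie over pairs of bands, so $g\ge\frac12(\sum_f|f|-u)-\Sigma$. The lemma follows. ∎

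### Step 7. The contradiction

Apply (4) to the description of the first $i$ levels. Different orders of the blocks give different occurrences, so we may take $J=K_1!\cdots K_i!$. Multiply by $W_i-W_{i+1}$, where $W_{i+1}=0$ after the last level. Sum over $i$ and take expectations.

By (12) and (13), the assembly data, the integers $K_i$, the stopping decisions and the terms $\log L$ contribute $o(aL)$ in total. Hence
$$\langle\mathrm{pat}\rangle+\langle\kappa\rangle+o(aL)\ \ge\ \sum_rM_r\log\frac1{p'(r)}+\mathbb E\sum_iW_i\log K_i!\,.$$
We have $\log K_i!\ge K_i\log K_i-O(K_i)$. So the freedom to order the blocks repays the tolls in Lemma 9, up to $O(a)$. By the definition of $p'$,
$$\sum_rM_r\log\frac1{p'(r)}\ \ge\ \sum_f\frac{|f|}2+3kL-k\log c-\sum_{r\text{ old}}M_r\log\pi_{|r|}.$$
Insert (16) and Lemma 9. After cancellation, what remains is
$$\frac{aL}4+k\log\frac1{c\,\omega\rho}\ \le\ o(aL)+o(k).$$
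Since $c\,\omega\rho=c/c_*<1$, this is false for large $l$. So $D$ does not exist. This proves Proposition 3 and completes the proof of the Theorem. ∎
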